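\documentclass{amsart}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\trace}{\operatorname{trace}}

\begin{document}

\title[Rate of convergence of the Abelian sandpile]{A rate of convergence and a convex limit shape for the Abelian sandpile}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Pegden and Smart proved that the Abelian sandpile formed from $n$ chips at the origin of $\mathbb{Z}^d$ has a scaling limit. Their argument gives no rate. We show that the rescaled odometer converges at rate $n^{-1/4}$ when $d=2$, and at a negative power of $\log n$ when $d\geq 3$. This yields rates for the chip configuration and for the set of toppled sites. In the plane we also prove that the limit shape is convex.
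\end{abstract}

\maketitle

\section{Introduction}

Place $n$ chips at the origin of $\Z^d$, where $d\geq2$. In the Abelian sandpile model \cite{BTW}, a site holding at least $2d$ chips may \emph{topple}, sending one chip to each neighbor. The process ends after finitely many topplings. The final configuration $s_n$ and the \emph{odometer} $v_n$, which counts the topplings at each site, are independent of the order of the moves \cite{Dhar}. Put $h:=n^{-1/d}$ and, for $x\in h\Z^d$,
\[
\bar s_n(x):=s_n(x/h),\qquad \bar v_n(x):=h^2v_n(x/h),\qquad \bar w_n:=\bar v_n-\Phi_n .
\]
Here $\Phi_n$ is the lattice analogue of the fundamental solution $\Phi$ of the Laplacian; subtracting it removes the singularity at the source. Pegden and Smart \cite{PS} proved that $\bar w_n$ converges locally uniformly to a function $w$, and that $\bar s_n$ converges weakly-$*$ to $s=\Delta w$. We write $v:=w+\Phi$, with $v(0)=+\infty$, and
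\[
T_n:=\{x\in h\Z^d\mid \bar v_n(x)>0\},\qquad \Omega:=\{x\in\R^d\mid v(x)>0\}.
\]

Several later works describe this limit. Levine, Pegden and Smart \cite{LPS1,LPS2} identified the equation it solves when $d=2$. Aleksanyan and Shahgholian \cite{AS} showed that $\partial\Omega$ is Lipschitz, and Bou-Rabee \cite{BR} extended the convergence to random backgrounds. Kalinin \cite{Kalinin} recently proved that every subsequential Hausdorff limit of the planar sets $T_n$ has four straight boundary segments; his paper also reports restrictions on corners due to Shmalo. The closest quantitative result is that of Pegden and Smart \cite{PS2}. They obtain a power rate for a Dirichlet problem on a square, using an explicit piecewise quadratic formula for its limit. No such formula is known for the point source. To our knowledge, no rate for the point source was known in any dimension, and the convexity of the limit shape was open.

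\begin{theorem}
\label{main}
Let $\ep_n:=n^{-1/4}$ if $d=2$. If $d\geq3$, fix $0<\gamma<\min\{1/2,2/d\}$ and let $\ep_n:=(\log n)^{-\gamma}$. There is a constant $C$ such that, for all $n\geq 2d$,
\begin{equation}
\label{rate}
\sup_{h\Z^d}|\bar w_n-w|\leq C\ep_n .
\end{equation}
Moreover, the Hausdorff distance between $T_n$ and $\Omega$ is at most $C\ep_n^{1/2}$, and
\begin{equation}
\label{weakrate}
\Big|\int_{\R^d}(\bar s_n-s)\varphi\,dx\Big|\leq C\ep_n^{1/2}\int_{\R^d}|D\varphi|\,dx\qquad\mbox{for all }\varphi\in C^1_0(\R^d).
\end{equation}
\end{theorem}

\begin{theorem}
\label{shape}
Let $d=2$. Then $\det D^2v\leq0$ almost everywhere, the set $\Omega$ is convex, and for all large $n$,
\[
(1-Cn^{-1/8})\,\Omega\cap h\Z^2\ \subseteq\ T_n\ \subseteq\ (1+Cn^{-1/8})\,\Omega .
\]
\end{theorem}

In lattice units, the planar case of \eqref{rate} gives $|v_n(x)-n\,v(x/\sqrt n)|\leq Cn^{3/4}$ for $|x|\geq n^{1/8}$. By \eqref{weakrate}, the averages of $\bar s_n$ and $s$ over a ball of radius $r$ differ by at most $C\ep_n^{1/2}/r$. We do not know whether the exponent $1/4$ is sharp, and we have not obtained a power rate for $d\geq3$; see Remark \ref{open}.

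\bigskip

As in \cite{PS}, the sandpile enters through the least action principle \cite{FLP}:
\begin{equation}
\label{least}
v_n=\min\{u:\Z^d\to\Z\mid u\geq0\mbox{ and }n\delta_0+\Delta^1u\leq2d-1\}.
\end{equation}
The limit solves an equation $G(D^2v)=0$ in $\Omega\setminus\{0\}$. The error estimates for monotone schemes of Krylov \cite{Krylov} and of Caffarelli and Souganidis \cite{CS} require the operator to be convex or uniformly elliptic, and $G$ has neither property when $d=2$ \cite{LPS2}.

We first show that $\bar v_n$ obeys the equation on balls of radius $r$ up to an error $h/r$. This is a finite-scale form of the construction in \cite[Lemma 4.1]{PS}. In the plane, we next prove that $D^2v$ is never positive definite, by counting the components of the set where an approximation of $v$ exceeds its Taylor polynomial. Arguments of this kind are classical for planar elliptic problems; compare \cite{FP}. It follows that any two Hessians of $v$ differ by a matrix of nonpositive determinant, even across the free boundary. Since the determinant is a null Lagrangian, these determinants are small on average at nearby points. This use of difference quotients is borrowed from \v{S}ver\'ak \cite{Sverak}. We deduce that the mollification of $v$ at scale $r$ becomes a subsolution or a supersolution after a correction of size $r$, and $r=h^{1/2}$ balances the two errors. Errors made near the source are absorbed by varying its mass. For $d\geq3$ the determinant is unavailable, and a square function estimate takes its place.

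\section{Preliminaries}

\subsection{Notation}

Constants $C,c>0$ depend only on $d$ and $\gamma$ unless stated otherwise. We write $S_d$ for the symmetric matrices and $q_A(x):=\frac12x^tAx$. The discrete Laplacian is $\Delta^hu(x):=h^{-2}\sum_{i,\pm}(u(x\pm he_i)-u(x))$. For a set $Q$, let $\partial^hQ$ consist of the points of $h\Z^d\setminus Q$ with a lattice neighbor in $Q$. Statements about lattice functions refer to lattice points, except that inside integrals we extend such functions by nearest-neighbor interpolation. We fix a smooth radial probability density $\kappa$ supported in $B_1$, and put $\kappa_r:=r^{-d}\kappa(\cdot/r)$. The letter $\sigma$ denotes a sign $\pm1$.

\subsection{The Laplacian}

We normalize $\Delta\Phi=-\delta_0$, with $\Phi=-\frac1{2\pi}\log|x|$ when $d=2$ and $\Phi\to0$ at infinity when $d\geq3$. The function $\Phi_n$ satisfies $\Delta^h\Phi_n=-n\delta_0$ and, by \cite[Chapter 4]{LL},
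\begin{equation}
\label{green}
|\Phi_n(x)-\Phi(x)|\leq Ch^2|x|^{-d}\qquad\mbox{for }x\in h\Z^d\setminus\{0\}.
\end{equation}
Thus $\Delta^h\bar w_n=\bar s_n$. We start from the following result \cite[Theorem 4.2]{PS}.

\begin{proposition}
\label{limit}
There is an $R_0\geq1$ such that $\bar v_n$ and $v$ vanish outside $B_{R_0}$. The functions $\bar w_n$ converge locally uniformly to $w$, and $\Delta w=s$ weakly, where $0\leq s\leq2d-1$.
\end{proposition}

Since $v$ has compact support and $\Delta v=s-\delta_0$, we have $w=-\Phi*s$. Hence $w\in W^{2,p}_{loc}(\R^d)$ for all $p<\infty$, and $w$ is twice differentiable almost everywhere. The function $\Delta^1\Phi$ is locally integrable and $O(|x|^{-d-2})$, so $\|\Delta^h\Phi\|_{L^1}=\|\Delta^1\Phi\|_{L^1}<\infty$. Therefore
\begin{equation}
\label{basic}
|Dw|\leq C,\qquad|\Delta^h(\bar w_n-w)|\leq C,\qquad|\bar w_n-w|\leq Ch^2\ \mbox{ outside }B_{R_0}.
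\end{equation}
As $\bar w_n$ is bounded on $B_1$ and $\Phi_n$ is large near the origin, there is a $\rho_0>0$ such that $v>0$ and $\bar v_n>0$ in $B_{\rho_0}$ for all large $n$.

\begin{proposition}
\label{harnack}
Suppose $u\geq0$ and $0\leq\Delta u\leq2d-1$ in $B_{4r}(x)$. If $u$ vanishes somewhere in $B_r(x)$, then $u(x)\leq Cr^2$. The same holds for lattice functions and $\Delta^h$ when $r\geq h$.
\end{proposition}

Indeed, $u$ is within $Cr^2$ of its harmonic replacement in $B_{4r}(x)$, to which the Harnack inequality applies (see \cite[Section 6.3]{LL} for the lattice).

\subsection{The sandpile operator}

Following \cite[Remark 4.3]{PS}, define
\[
G(A):=\inf\{t\in\R\mid\mbox{some }g:\Z^d\to\Z\mbox{ has }\Delta^1g\leq2d-1\mbox{ and }g\geq q_{A-tI}\}.
\]
This function is nondecreasing on $S_d$, and
\begin{equation}
\label{G}
G(A+tI)=G(A)+t,\qquad|G(A)-d^{-1}\trace A|\leq2,\qquad G(I)\leq0 .
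\end{equation}
For the upper bound in the middle, take $g=\lceil q_{A-tI}\rceil$ with $t=d^{-1}\trace A$. For the lower bound, evaluate $\Delta^1g$ at a minimum point of $g-q_{A-t'I}$ with $t'>t$. For the last inequality, add constants to
\[
g_0(x):=\tfrac12\textstyle\sum_ix_i(x_i+1),
\]
which is a nonnegative integer on $\Z^d$ and has $\Delta^1g_0=d$.

\subsection{Elliptic estimates}

We quote four results. The first is a form of the Alexandrov--Bakelman--Pucci principle \cite[Section 9.1]{GT}.

\begin{proposition}
\label{abp}
Let $D\subseteq\R^d$ be bounded and open, and $u\in C(\bar D)\cap W^{2,p}_{loc}(D)$ with $p>d$. If $\inf_Du<\inf_{\partial D}u$, then $D^2u>0$ on a set of positive measure.
\end{proposition}

The second combines \cite{CNS} with the Alexandrov estimate \cite[Lemma 9.2]{GT}.

\begin{proposition}
\label{ma}
If $\mu$ is smooth and positive on a closed disk $\bar B_R\subseteq\R^2$, there is a smooth convex $\phi$ on $B_R$ with $\det D^2\phi=\mu^2$ and $|\phi|\leq CR\|\mu\|_{L^2(B_R)}$.
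\end{proposition}

The third combines Nirenberg's regularity theorem \cite{Nirenberg}, \cite[Section 17.3]{GT} with the Hartman--Wintner theorem \cite{HW}, applied to the linear equation solved by $u-q$.

\begin{proposition}
\label{sectors}
Let $H:S_2\to\R$ be smooth and uniformly elliptic, and let $u$ be a viscosity solution of $H(D^2u)=0$ in a connected open subset of $\R^2$. Then $u$ is smooth. Let $q$ be its second-order Taylor polynomial at a point $x$. Either $u\equiv q$, or for some $j\geq3$ there are $2j$ open segments issuing from $x$ on which, in cyclic order, $u-q$ is alternately positive and negative.
\end{proposition}

For the fourth, define
\[
\beta(x,r):=r^{-2}\inf_q\sup_{B_r(x)}|w-q|,
\]
where $q$ ranges over polynomials of degree at most two.

\begin{proposition}
\label{square}
If $2\leq p\leq k<\infty$ and $p>d/2$, then
\[
\int_{B_{2R_0}}\Big(\int_0^1\beta(x,r)^p\,\frac{dr}r\Big)^{k/p}dx<\infty .
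\]
\end{proposition}

Estimates of this type go back to Dorronsoro \cite{Dorronsoro}. This one is the characterization of the space $F^2_{k,p}$ by local oscillations \cite[Theorem 3.5.1]{Triebel}, applied to a smooth cutoff of $w$, which lies in $W^{2,k}=F^2_{k,2}\subseteq F^2_{k,p}$.

\section{Comparison with quadratics}

Rounding a slope to an integer vector costs $O(R)$ on a lattice ball of radius $R$. The next lemma says that nothing else is lost in comparing the odometer with a quadratic. Its constant does not depend on the size of the Hessian, which matters near the source.

\begin{lemma}
\label{touch}
Let $C_0:=2+\sqrt d$, $x_0\in h\Z^d$, $r\geq h$ and $0\notin B_r(x_0)$. Suppose a quadratic polynomial $q$ satisfies
\[
\sigma(\bar v_n-q)\leq\sigma(\bar v_n-q)(x_0)-C_0hr\qquad\mbox{on }\partial^hB_r(x_0).
\]
If $\sigma=1$, suppose also that $\bar v_n>0$ in $B_r(x_0)$. Then $\sigma G(D^2q)\geq0$.
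\end{lemma}

\begin{proof}
We undo the scaling, keeping the names $x_0$ and $q$. Put $R:=r/h$ and $Q:=B_R(x_0)\cap\Z^d$. The margin in the hypothesis becomes $C_0R$, and $|x-x_0|_1\leq2\sqrt dR$ on $Q\cup\partial^1Q$.

Let $\sigma=-1$. For $y\in\Z^d$, the function $q(x)-q(x-y)$ is affine. Rounding its slope and its value at $x_0+y$ gives an affine function $\ell_y$ with integer coefficients. Define
\[
g(x):=\min\{v_n(x-y)+\ell_y(x)\mid x-y\in Q\cup\partial^1Q\}.
\]
The term indexed by $y$ differs from $q(x)+(v_n-q)(x-y)$ by at most $\frac12+\sqrt dR$, and by at most $\frac12$ if $x-y=x_0$. Since $C_0R>1+\sqrt dR$, the minimum is attained at some $y$ with $x-y\in Q$. This $y$ also competes at every neighbor of $x$, so $\Delta^1g(x)\leq\Delta^1v_n(x-y)\leq2d-1$. As $g-q$ is bounded, $G(D^2q)\leq0$.

Let $\sigma=1$, and suppose $G(D^2q)<0$. Then there is a $g:\Z^d\to\Z$ with $\Delta^1g\leq2d-1$ and $g-q\to\infty$ at infinity. Translate $g$ so that a minimum point of $g-q$ is carried to $x_0$, and add an integer linear function to match the resulting change in the slope of $q$ up to rounding. The new function $g$ satisfies
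\[
(g-q)(x)\geq(g-q)(x_0)-\tfrac12|x-x_0|_1 .
\]
By the hypothesis, $g-v_n>(g-v_n)(x_0)$ on $\partial^1Q$. Add an integer to $g$ so that $\min_Q(g-v_n)=-1$. Then $g\geq v_n$ on $\partial^1Q$, and $g\geq0$ on $Q$. Replacing $v_n$ by $\min\{v_n,g\}$ on $Q$ now contradicts \eqref{least}.
\end{proof}

Letting $n\to\infty$ recovers the equation of \cite{PS}.

\begin{lemma}
\label{viscosity}
Let $x\neq0$ and $\varphi\in C^2$. If $v-\varphi$ has a local minimum at $x$, then $G(D^2\varphi(x))\leq0$. If it has a local maximum at $x$ and $v(x)>0$, then $G(D^2\varphi(x))\geq0$. In particular, $G(D^2v)=0$ almost everywhere in $\Omega$.
\end{lemma}

\begin{proof}
Let $q$ be the Taylor polynomial of $\varphi$ at $x$, minus $\eta|\cdot-x|^2$ in the first case and plus $\eta|\cdot-x|^2$ in the second. Then $v-q$ has a strict local extremum at $x$. Lemma \ref{touch} applies for a fixed small $r$ and large $n$, with $x_0$ a lattice point nearest to $x$. Let $\eta\to0$. At a point where $v$ is twice differentiable, take $\varphi$ to be the Taylor polynomial of $v$ perturbed in the same way.
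\end{proof}

We also need the usual nondegeneracy property of obstacle problems.

\begin{lemma}
\label{growth}
Every $y\in\Omega$ is joined to the origin by a path on which $v(z)>\frac14|z-y|^2$. If $y\in T_n$, $r\geq h$ and $0\notin B_r(y)$, then $\bar v_n\geq\frac12r^2-Chr$ somewhere on $\partial^hB_r(y)$.
\end{lemma}

\begin{proof}
Consider the component of $\{v>\frac14|\cdot-y|^2\}$ containing $y$. If it missed the origin, then $v-\frac14|\cdot-y|^2$ would have a positive maximum in it. Lemma \ref{viscosity} would give $G(I/2)\geq0$, contrary to \eqref{G}.

For the second claim, let $g:=h^2g_0((\cdot-y)/h)$. If $\bar v_n\leq g$ on $\partial^hB_r(y)$, we may replace $\bar v_n$ by $\min\{\bar v_n,g\}$ in $B_r(y)$. This competitor vanishes at $y$, contradicting \eqref{least}.
\end{proof}

\section{Convexity}

In this section and the next, $d=2$.

\begin{lemma}
\label{saddle}
The set where $D^2v>0$ has measure zero.
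\end{lemma}

\begin{proof}
Since $D^2v=0$ almost everywhere on $\{v=0\}$, it suffices to rule out a point $x_0\in\Omega\setminus\{0\}$ at which $v$ is twice differentiable and $D^2v(x_0)>0$. Suppose there is one. Then there are a strictly convex quadratic $\psi$ and a closed disk $B\subseteq\Omega\setminus\{0\}$ centered at $x_0$ such that $v-\psi$ has a strict minimum over $B$ at $x_0$.

We first regularize the equation. Mollify $G$ at scale $\eta$, multiply by $1-\eta$, and add $\frac\eta2\trace$. By \eqref{G}, the result $G_\eta$ is smooth and uniformly elliptic, and $|G_\eta-G|\leq K\eta$ for an absolute constant $K$. Let $\rho>0$ be small, with $\bar B_\rho\cap B=\emptyset$. Let $u$ be the viscosity solution \cite{CIL} of the obstacle problem
\[
\max\{G_\eta(D^2u),-u\}=0\quad\mbox{in }B_{2R_0}\setminus\bar B_\rho,\qquad u=v\quad\mbox{on the boundary}.
\]
Fix $0\leq\zeta\in C_0^\infty(B_{2R_0})$ with $D^2\zeta=-I$ near $\bar B_{R_0}$. For small $\eta$, the function $v+K\eta\zeta$ is a supersolution and $v-K\eta\zeta$ is a subsolution. This follows from Lemma \ref{viscosity} in $\bar B_{R_0}$, and from $v=0$ and $G(0)\leq-1$ elsewhere. By comparison, $|u-v|\leq K\eta\zeta$. Extend $u$ by $v$ to the rest of the plane. Then $G_\eta(D^2u)\leq0$ outside $\bar B_\rho$, with equality in $P:=\{u>0\}\setminus\bar B_\rho$, where $u$ is smooth.

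For small $\eta$, we have $B\subseteq P$, and $u-\psi$ has a local minimum at an interior point $x_1$ of $B$. Let $q$ be the second-order Taylor polynomial of $u$ at $x_1$. Then $D^2q>0$ and $G_\eta(D^2q)=0$, so $|D^2q|\leq C$ by \eqref{G}. Also $Dq(x_1)=D\psi(x_1)$ and $|q(x_1)-v(x_1)|\leq C\eta$. Thus $q$ is bounded on $B_1$ independently of $\rho$ and $\eta$. We may therefore assume $\rho$ was chosen so small that $u>q$ on $\bar B_\rho$. We make two observations.

\emph{The set $\{u<q\}$ has no bounded component.} Such a component would avoid $\bar B_\rho$, and would violate the comparison between the supersolution $u$ and the solution $q$.

\emph{The set $\{u>q\}$ has at most two components.} It is bounded, and it contains the connected sets $\bar B_\rho$ and $\{q<0\}$, the second of which may be empty. On a component meeting neither of them, $u>q\geq0$. That component would lie in $P$, violating the maximum principle.

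Apply Proposition \ref{sectors} in the component $P_1$ of $P$ containing $x_1$. If $u\equiv q$ in $P_1$, then $\bar P_1$ avoids $\bar B_\rho$. So the convex function $q$ is positive in $P_1$ and zero on $\partial P_1$, which is impossible. Hence there are at least six segments from $x_1$ with alternating signs. Two of the positive ones lie in the same component of $\{u>q\}$. Joining them within this component gives a Jordan curve on which $u\geq q$, and which near $x_1$ consists of these two segments. Each of the two angles between them contains a negative segment. The curve therefore encloses a component of $\{u<q\}$, a contradiction.
\end{proof}

By Proposition \ref{abp}, $v$ now obeys a minimum principle: if $\ell$ is affine, $D$ is bounded and open, and $v\geq\ell$ on $\partial D$, then $v\geq\ell$ in $D$. (Remove from $D$ a small closed disk about the origin on which $v>\ell$.)

\begin{lemma}
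\label{convex}
The set $\Omega$ is convex. If $B_\delta(x)\subseteq\Omega$, then $v(x)\geq\delta^2/36$.
\end{lemma}

\begin{proof}
We claim that $v(x)\geq\delta^2/4$ whenever $B_\delta(x)$ lies in a triangle with vertices $y_1,y_2,y_3\in\Omega$. Both assertions follow. Indeed, since $\Omega$ is open, each point of its convex hull is interior to such a triangle. Also, any open disk of radius $\delta$ contains a concentric closed triangle of inradius $\delta/3$.

Suppose $v(x)<\delta^2/4$. Join each $y_i$ to the origin by the path from Lemma \ref{growth}. These paths miss $x$, since $|x-y_i|\geq\delta$. Each side of the triangle forms a loop with the paths from its endpoints, and the winding numbers of the three loops about $x$ sum to $\pm1$. So for one loop, say that of the side $y_1y_2$, the point $x$ lies in a bounded component of the complement.

Let $\xi$ be the signed distance to the line through $y_1$ and $y_2$, with $\xi(x)\geq\delta$, and put $\ell:=\frac12\delta\xi-\frac14\delta^2$. Then $\ell\leq\frac14\xi^2$, and $\frac14\xi^2\leq v$ on the loop. The minimum principle gives $v(x)\geq\ell(x)\geq\delta^2/4$, a contradiction.
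\end{proof}

\section{Convergence in the plane}

For $\frac12\leq m\leq2$, let $v^m(x):=m\,v(x/\sqrt m)$. This is the limiting odometer for a source of mass $m$, and it vanishes outside $B_{2R_0}$. Define
\[
F(A):=\max\{G(A),\lambda_{\min}(A)\},
\]
where $\lambda_{\min}$ is the least eigenvalue. Lemmas \ref{viscosity} and \ref{saddle}, together with $F(0)=0$, show that
\[
F(D^2v^m)=0\qquad\mbox{almost everywhere in }\R^2 .
\]
Like $G$, the function $F$ is nondecreasing and satisfies $F(A+tI)=F(A)+t$. A $2\times2$ symmetric matrix with positive determinant is definite, so
\begin{equation}
\label{det}
\det(A-B)\leq0\qquad\mbox{if }F(A)=F(B)=0\mbox{ or }G(A)=G(B)=0 .
\end{equation}

\begin{lemma}
\label{energy}
If $0<\rho\leq1$ and $|z|\leq\rho/8$, then
\[
\int_{|x|\geq\rho/2}\big|\det\big(D^2v^m(x+z)-D^2v^m(x)\big)\big|\,dx\leq C|z|^2\rho^{-4}.
\]
\end{lemma}

\begin{proof}
Let $f:=v^m(\cdot+z)-v^m$, which has compact support. By \eqref{det}, $\det D^2f\leq0$ almost everywhere. Take a smooth $\chi\geq0$ that vanishes in $B_{\rho/4}$, equals $1$ outside $B_{\rho/2}$, and has $|D^2\chi|\leq C\rho^{-2}$. Two integrations by parts, justified by approximation in $W^{2,2}$, give
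\[
-\int\chi\det D^2f=\frac12\int\big(\chi_{22}f_1^2-2\chi_{12}f_1f_2+\chi_{11}f_2^2\big)\leq\frac{C|z|^2}{\rho^2}\int_{B_\rho\setminus B_{\rho/8}}|D^2v^m|^2 .
\]
The last integral is at most $C\rho^{-2}$, because $|D^2\Phi|\leq C|x|^{-2}$ and $D^2w\in L^2_{loc}$.
\end{proof}

The main step is an approximate maximum principle for $\bar v_n-v^m$ on annuli.

\begin{lemma}
\label{annulus}
Let $\Lambda\geq16$, let $n$ be large, and let $h^{1/3}\leq\rho\leq1$. Put $f:=\sigma(\bar v_n-v^m)$ and
\[
\cA:=\{x\in h\Z^2\mid\rho\leq|x|\leq\Lambda\rho\},\qquad\cA':=\{x\in\cA\mid|x|\leq2\rho\mbox{ or }|x|\geq\Lambda\rho/2\}.
\]
There is a constant $C_\Lambda$ such that
\[
\max_{\cA}f\leq\max\{\max_{\cA'}f,\,0\}+C_\Lambda\sqrt{h\rho}.
\]
If $\bar v_n$ and $v^m$ are positive in $\bar B_{\Lambda\rho}$, then the term $0$ may be omitted.
\end{lemma}

\begin{proof}
Write $V:=v^m$ and set
\[
r:=\sqrt{h\rho^3},\qquad t:=2C_0h/r,\qquad V_r:=V*\kappa_r .
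\]
Then $h\leq r\leq\sqrt h\,\rho$. Since $\kappa$ is radial and $0\leq\Delta V\leq3$ away from the origin, $|V_r-V|\leq Cr^2\leq C\sqrt{h\rho}$ outside $B_\rho$.

\emph{Step 1: a convex correction.} For $\rho\leq|x|\leq\Lambda\rho$, define $\tau(x)\geq0$ by
\[
\tau(x)^2:=r^{-4}\int_{B_{4r}(x)}\int_{B_{4r}(x)}\big|\det\big(D^2V(y)-D^2V(y')\big)\big|\,dy\,dy' .
\]
This function is continuous. By Lemma \ref{energy} and Fubini's theorem, $\|\tau\|_{L^2}\leq Cr\rho^{-2}$. Choose a smooth positive $\mu$ on $\bar B_{2\Lambda\rho}$ that strictly exceeds $\tau$ on the annulus and has $\|\mu\|_{L^2}\leq Cr\rho^{-2}$. Proposition \ref{ma} gives a convex $\phi_0$ with $\det D^2\phi_0=\mu^2$ and $|\phi_0|\leq C_\Lambda r/\rho$. With an absolute constant $K$ to be fixed below, put
\[
\phi(x):=\frac{18K}{|B_{3r}|}\int_{B_{3r}(x)}\phi_0\,dy+\frac t2|x|^2 .
\]
Since $r/\rho=h\rho^2/r=\sqrt{h\rho}$, we have $|\phi|\leq C_\Lambda\sqrt{h\rho}$ on $\cA$.

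Let $\varphi:=V_r-\sigma\phi$, and let $x_0$ maximize $\sigma(\bar v_n-\varphi)$ over $\cA$. Then
\[
\max_{\cA}f\leq f(x_0)+C_\Lambda\sqrt{h\rho}.
\]
We are done if $x_0\in\cA'$, so assume $x_0\notin\cA'$. We will show that $\bar v_n$ vanishes somewhere in $B_r(x_0)$ if $\sigma=1$, and that $V$ vanishes somewhere in $B_{3r}(x_0)$ if $\sigma=-1$. Proposition \ref{harnack} then gives $f(x_0)\leq Cr^2$, which proves both assertions.

\emph{Step 2: the Hessians near $x_0$.} Define
\[
M:=\frac K{|B_r|}\int_{B_r(x_0)}D^2\phi_0\,dy,\qquad\tau_0:=\min_{\bar B_r(x_0)}\tau .
\]
For $x\in B_{2r}(x_0)$ we have $B_{3r}(x)\supseteq B_r(x_0)$, so $D^2\phi(x)\geq2M+tI$. Concavity of $\sqrt{\det}$ on positive definite matrices gives $\det M>K^2\tau_0^2$.

The determinant is a quadratic form on $S_2$. Hence, for a scalar function $g$ and a matrix function $X$,
\[
\det\int gX=\Big(\int g\Big)\int g\det X-\frac12\iint g(y)g(y')\det\big(X(y)-X(y')\big)\,dy\,dy' .
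\]
Let $H:=D^2V_r$ and $x,x'\in\bar B_{2r}(x_0)$. We apply this identity with $X=D^2V$ and $g=\kappa_r(x-\cdot)-\kappa_r(x'-\cdot)$, and then with $X=D^2V-B$ and $g=\kappa_r(x-\cdot)$. In both cases $|g|\leq Cr^{-2}$ and $g$ is supported in $B_{3r}(x_0)$, so the double integral is at most $C\tau_0^2$ in absolute value. Fixing $K$ large, we obtain
\begin{equation}
\label{pair}
\det(H(x)-H(x'))>-\det M
\end{equation}
and, whenever $\det(D^2V-B)\leq0$ almost everywhere in $B_{3r}(x_0)$,
\begin{equation}
\label{mean}
\det(H(x)-B)<\det M .
\end{equation}

Let $x_1$ maximize $\sigma\trace(M^{-1}H)$ over $\bar B_{2r}(x_0)$. For $x$ in this disk, the matrix $\sigma M^{-1/2}(H(x)-H(x_1))M^{-1/2}$ has nonpositive trace. By \eqref{pair}, its determinant exceeds $-1$. Its eigenvalues are therefore less than $1$, so $\sigma(H(x)-H(x_1))\leq M$. With $A:=H(x_1)-\sigma M$, it follows that
\[
\sigma(D^2\varphi-A)\leq-tI\qquad\mbox{in }B_{2r}(x_0).
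\]
Let $q$ be the quadratic with Hessian $A$ that agrees with $\varphi$ to first order at $x_0$. By the choice of $x_0$ and Taylor's theorem,
\begin{equation}
\label{margin}
\sigma(\bar v_n-q)\leq\sigma(\bar v_n-q)(x_0)-C_0hr\qquad\mbox{on }\partial^hB_r(x_0).
\end{equation}

\emph{Step 3: conclusion.} Let $\sigma=1$. If $F(A)\geq0$, then $F(B)=0$ for some $B=H(x_1)-\lambda M$ with $\lambda\geq1$. This contradicts \eqref{mean}, which applies by \eqref{det}. So $G(A)\leq F(A)<0$. By \eqref{margin} and Lemma \ref{touch}, $\bar v_n$ must vanish somewhere in $B_r(x_0)$.

Let $\sigma=-1$, and suppose $V>0$ in $B_{3r}(x_0)$. Then $G(D^2V)=0$ almost everywhere there. Lemma \ref{touch} gives $G(A)\leq0$, so $G(B)=0$ for some $B=H(x_1)+\lambda M$ with $\lambda\geq1$. This again contradicts \eqref{mean}.
\end{proof}

It remains to join the annuli, using the freedom in $m$.

\begin{proof}[Proof of \eqref{rate} for $d=2$]
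We may assume $n$ is large. Fix $\sigma$, and put $e:=\sigma(\bar w_n-w)$ and $E:=\sup_{h\Z^2}e$. We must show that $E\leq C\sqrt h$.

For $m\neq1$, let $\Psi_m:=(v^m-v)/(m-1)$. We have
\[
v^m(x)=m\Phi(x)+\frac{m\log m}{4\pi}+m\,w(x/\sqrt m).
\]
Differentiating in $m$ and using $|Dw|\leq C$, we find constants $c_m$ such that
\begin{equation}
\label{psi}
|\Psi_m(x)-\Phi(x)-c_m|\leq C|x|,\qquad|c_m|\leq C .
\end{equation}
For $0<a\leq\frac12$, put $m:=1+\sigma a$ and $f_a:=\sigma(\bar v_n-v^m)$. By \eqref{green},
\begin{equation}
\label{fa}
f_a=e-a\Psi_m+O(h^{4/3})\qquad\mbox{for }|x|\geq h^{1/3}.
\end{equation}

\emph{Step 1: near the source.} Let $\theta(x):=(|x|^2+h^{2/3})^{1/4}$, so that
\[
\Delta\theta=(|x|^2+h^{2/3})^{-7/4}\big(h^{2/3}+\tfrac14|x|^2\big).
\]
Let $x_*$ maximize $e+K\sqrt h\,\theta$ over $B_{3R_0}\cap h\Z^2$. We claim that $|x_*|\geq\rho_*$, for a small constant $\rho_*>0$ and a large constant $K$.

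The function $\theta$ varies on the scale $h^{1/3}\gg h$, so $\Delta^h\theta\geq ch^{-1/2}$ for $|x|\leq4h^{1/3}$. At such points, \eqref{basic} gives $\Delta^h(e+K\sqrt h\,\theta)>0$ when $K$ is large. Thus $|x_*|>4h^{1/3}$.

Suppose $|x_*|<\rho_*$, and take $\rho:=|x_*|/4$ and $\Lambda:=16$ in Lemma \ref{annulus}. Regard $\theta$ as a function of $\log|x|$. On the annulus, its first derivative lies in $(0,C\sqrt\rho\,]$, and its second derivative is $|x|^2\Delta\theta\geq c\sqrt\rho$. On $\cA'$ we have $|\log(|x|/|x_*|)|\geq\log2$. So, for some $0<b\leq C$,
\[
\theta(x)-\theta(x_*)\geq-b\sqrt\rho\,\big(\Phi(x)-\Phi(x_*)\big)+c\sqrt\rho\qquad\mbox{on }\cA'.
\]
Set $a:=bK\sqrt{h\rho}$. The maximality of $x_*$, with \eqref{psi} and \eqref{fa}, gives
\[
f_a\leq f_a(x_*)-(c-C\rho)K\sqrt{h\rho}+Ch^{4/3}\qquad\mbox{on }\cA'.
\]
Choose $\rho_*\leq\min\{\rho_0,1\}/8$ so small that $C\rho_*\leq c/2$. Then $\bar v_n$ and $v^m$ are positive in $\bar B_{16\rho}$. Since $h^{4/3}\leq\sqrt{h\rho}$, the last display contradicts Lemma \ref{annulus} when $K$ is large. This proves the claim, and hence
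\begin{equation}
\label{inner}
E\leq\sup_{|x|\geq\rho_*}e+C\sqrt h .
\end{equation}

\emph{Step 2: away from the source.} By \eqref{psi}, and since $\Psi_m=0$ outside $B_{2R_0}$, there are constants $S\geq0$ and $0<\rho<\rho_*$ such that, for all $m$,
\[
\Psi_m\leq S\quad\mbox{for }|x|\geq\rho_*,\qquad\Psi_m\geq S+1\quad\mbox{for }0<|x|\leq2\rho .
\]
Apply Lemma \ref{annulus} to $f_a$ with this $\rho$ and $\Lambda:=4R_0/\rho$. Note that $f_a=0$ outside $B_{2R_0}$. Using \eqref{inner} to bound $\max_{\cA}f_a$ from below, we obtain
\[
E-aS\leq\max\{E-a(S+1),\,0\}+C_1\sqrt h,
\]
where $C_1$ does not depend on $a$. Take $a:=2C_1\sqrt h$. The maximum cannot then be given by its first term. Therefore $E\leq aS+C_1\sqrt h\leq C\sqrt h$.
\end{proof}

\section{Convergence in all dimensions}

For $d\geq3$, we show that a large error prevents $w$ from being close to a quadratic at many points and many scales.

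\begin{proof}[Proof of \eqref{rate} for $d\geq3$]
Again put $e:=\sigma(\bar w_n-w)$ and $E:=\sup_{h\Z^d}e$. We may assume that $n$ is large and $E\geq1/\log n$. Let $t:=E/(16R_0^2)$, and note that $t\leq C$.

\emph{Step 1: contact points.} For $b\in B_t$, choose a point $x_b$ maximizing $e+\frac t2|x|^2+b\cdot x$ over $B_{2R_0}\cap h\Z^d$. The added terms are at most $E/4$ in absolute value. So $e(x_b)\geq E/2$, and $x_b\in B_{R_0}$ by \eqref{basic}. At $x_b$, the $d$ second difference quotients of $e+\frac t2|x|^2$ are nonpositive, and by \eqref{basic} their sum is at least $-C$. The vectors $b$ that give a fixed point $x_b$ therefore lie in a cube of side $Ch$. Hence there are at least $c(t/h)^d$ distinct points $x_b$. After decreasing $c$, at least this many lie outside $B_{ct}$.

\emph{Step 2: no flat scale.} Let $x_0$ be one of these points outside $B_{ct}$, and let $h^{1/2}\leq r\leq h^{1/4}$. We claim that $\beta(x_0,2r)\geq t/800$.

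Suppose not. On $B_{2r}(x_0)$, the function $\Phi$ is within $Cr^3t^{-d-1}$ of a quadratic, and $|\Phi_n-\Phi|\leq Ch^2t^{-d}$. Both errors are $o(tr^2)$ as $n\to\infty$. Thus, for some quadratic $q$,
\[
|v-q|\leq tr^2/100\quad\mbox{and}\quad|\Phi_n-\Phi|\leq tr^2/100\qquad\mbox{in }B_{2r}(x_0).
\]
Since $e(x_0)\geq E/2\gg r^2$, Proposition \ref{harnack} shows that $\bar v_n>0$ in $B_r(x_0)$ if $\sigma=1$, and that $v>0$ there if $\sigma=-1$.

By maximality, $e(x)\leq e(x_0)-\ell(x-x_0)-\frac t2|x-x_0|^2$ in $B_{2r}(x_0)$, for some linear $\ell$. Put $\tilde q(x):=q(x)-\sigma\ell(x-x_0)-\sigma\frac t4|x-x_0|^2$. Then
\[
\sigma(\bar v_n-\tilde q)\leq\sigma(\bar v_n-\tilde q)(x_0)-tr^2/5\qquad\mbox{on }\partial^hB_r(x_0).
\]
As $tr\gg h$, Lemma \ref{touch} gives $\sigma G(D^2q)\geq t/2$. On the other hand, the function $\sigma(v-q)+\frac t8|x-x_0|^2$ attains its minimum over $\bar B_r(x_0)$ in the interior. Lemma \ref{viscosity} then gives $\sigma G(D^2q)\leq t/4$. This contradiction proves the claim.

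\emph{Step 3: summing over scales.} If $x$ lies in the cube of side $h$ centered at such an $x_0$, then $B_{3r}(x)\supseteq B_{2r}(x_0)$, so $\beta(x,3r)\geq ct$. Thus, for fixed $p$,
\[
\int_0^1\beta(x,r)^p\,\frac{dr}r\geq c\,t^p\log n
\]
on a subset of $B_{2R_0}$ of measure at least $ct^d$. Proposition \ref{square} yields
\[
t^{d+k}(\log n)^{k/p}\leq C_{p,k}.
\]
Choose $p$ with $\max\{2,d/2\}<p<1/\gamma$, and then $k\geq p$ so large that $k/(p(d+k))\geq\gamma$. This gives $E\leq C(\log n)^{-\gamma}$.
\end{proof}

The remaining statements follow from \eqref{rate}.

\begin{proof}[Proof of Theorems \ref{main} and \ref{shape}]
We may assume $n$ is large. Note that $h\leq\ep_n$. Let $r:=\ep_n^{1/2}$ and $\varphi_r:=\varphi*\kappa_r$. Then
\[
\|\varphi-\varphi_r\|_{L^1}\leq Cr\|D\varphi\|_{L^1},\qquad\|D^2\varphi_r\|_{L^1}\leq Cr^{-1}\|D\varphi\|_{L^1}.
\]
Summation and integration by parts give
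\[
\int(\bar s_n-s)\varphi_r=\int(\bar w_n-w)\Delta^h\varphi_r+\int w\,(\Delta^h-\Delta)\varphi_r .
\]
The second difference quotient in direction $e_i$ is an average of $\partial_i^2\varphi_r$ over a segment of length $2h$. Since $w$ is Lipschitz, the right side is at most $C(\ep_n+h)\|D^2\varphi_r\|_{L^1}$ in absolute value. As $\bar s_n-s$ is bounded, \eqref{weakrate} follows.

By \eqref{rate} and \eqref{green}, $|\bar v_n-v|\leq C\ep_n$ outside $B_{\rho_0/2}$, and both functions are positive in $B_{\rho_0}$. Let $\delta:=K\ep_n^{1/2}$ with $K$ a large constant. If $y\in\Omega\setminus B_{\rho_0}$, Lemma \ref{growth} gives a point $z$ with $|z-y|=\delta$ and $v(z)>\delta^2/4$. A lattice point nearest to $z$ then lies in $T_n$. If $y\in T_n\setminus B_{\rho_0}$, the same lemma gives a point $z\in\partial^hB_\delta(y)$ with $\bar v_n(z)\geq\delta^2/4$, and then $z\in\Omega$. This bounds the Hausdorff distance and completes Theorem \ref{main}.

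Finally, let $d=2$. The first two assertions of Theorem \ref{shape} are $F(D^2v)=0$ combined with \eqref{det} at $B=0$, and Lemma \ref{convex}. Since $\Omega$ is convex and contains $B_{\rho_0}$, the Hausdorff bound gives the outer inclusion. If $x\in(1-\delta)\Omega$, then $B_{\delta\rho_0}(x)\subseteq\Omega$, so $v(x)\geq\delta^2\rho_0^2/36$ by Lemma \ref{convex}. For large $K$, every such lattice point lies in $T_n$.
\end{proof}

\begin{remark}
\label{open}
Two questions remain open. The first is whether \eqref{rate} holds with a power of $n$ for $d\geq3$. Our planar proof rests on \eqref{det}, and in higher dimensions the determinant of an indefinite matrix can have either sign.

The second is the optimal planar exponent. Within distance $h^{1/3}$ of the source, $D^2\Phi$ changes by at least a constant between neighboring sites. We see no reason for the average of $\bar s_n$ to match that of $s$ there, and a mismatch would cause an error of order $h^{2/3}$. This suggests that no exponent better than $1/3$ is possible, but it is only a heuristic.
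\end{remark}

\end{document}
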